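\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}\newcommand{\cI}{\mathcal I}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}\newcommand{\fh}{\mathfrak h}
\newcommand{\tW}{\widetilde W}\newcommand{\tw}{\widetilde w}\newcommand{\tu}{\widetilde u}
\newcommand{\rbar}{\overline r}\newcommand{\rhobar}{\overline\rho}
\newcommand{\Qbar}{\overline{\Q}_p}\newcommand{\Rbar}{\overline R}
\DeclareMathOperator{\Adm}{Adm}\DeclareMathOperator{\sgn}{sgn}
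\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Mat}{Mat}\DeclareMathOperator{\lgth}{length}
\DeclareMathOperator{\ch}{ch}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\St}{\mathrm{St}}

\title{Serre weights for split groups of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Serre weights of any patching functor for a tame and sufficiently generic mod $p$ parameter of a split simply connected group of arbitrary type, provided that one obvious weight occurs. Under the same proviso and a large image assumption, we deduce the weight part of Serre's conjecture for definite symplectic groups of every rank.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Serre weights beyond $\GL_n$}
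Let $\rbar$ be a mod $p$ Galois representation attached to an automorphic form on a reductive group. The weight part of Serre's conjecture asks for the set $W(\rbar)$ of irreducible mod $p$ coefficient systems in whose cohomology $\rbar$ appears. When the restriction $\rhobar$ of $\rbar$ to the places above $p$ is tame and generic, there is a conjectural answer $W^?(\rhobar)$. It is due to Herzig \cite{Her} for $\GL_n$, to Herzig and Tilouine \cite{HT} for $\GSp_4$, and to Gee, Herzig and Savitt \cite{GHS} for unramified groups.

The set $W^?(\rhobar)$ contains one \emph{obvious} weight for each element of the Weyl group. These are the weights explained by crystalline lifts valued in the normalizer of a torus. In large rank most predicted weights are not obvious, and producing them is the main difficulty.

For definite unitary groups the conjecture was proved by Le, Le Hung, Levin and Morra \cite{MLM}, when $\rhobar$ avoids the zeros of an inexplicit polynomial. Le and Le Hung \cite{LLH} extended this to $\GL_n$ over CM fields. See \cite{BLL} for recent results in dimension three, and \cite{Lee,LLHL} for $\GSp_4$. For general groups, Bhatt, Gee and Kisin \cite{BGK} have found constraints on reductions of crystalline representations, which bear on the upper bound for $W(\rbar)$. To our knowledge, the lower bound has not been proved for any simple group outside types $A$ and $C_2$.

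\subsection{Results}
Our main result is uniform in the root system. It concerns patching functors, which axiomatize the output of the Taylor--Wiles method (Definition \ref{def:patch}).

\begin{thm}[see Theorems \ref{thm:WE} and \ref{thm:main}]\label{thm:introlocal}
Let $G$ be a split, semisimple, simply connected group over $\Z_p$ with dual group $H$. There is a constant $C$, depending only on the largest rank of a simple factor of $G$, with the following property. Let $\rhobar:G_{\Q_p}\to H(\F)$ be tame and $C$-generic, and let $W_M$ be the set of Serre weights of a patching functor $M$ for $\rhobar$. Then $W_M\subset W^?(\rhobar)$. If $W_M$ contains an obvious weight, then $W_M=W^?(\rhobar)$.
\end{thm}

\begin{thm}[see Theorem \ref{thm:global}]\label{thm:introglobal}
Let $F$ be a totally real field of even degree in which $p$ splits completely. Consider the form of $\Sp_{2n}$ over $F$ that is compact at infinity and split at all finite places. Let $\rbar:G_F\to\SO_{2n+1}(\F_q)$ be continuous. Assume that
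\begin{itemize}
\item the image of $\rbar$ contains the commutator subgroup of $\SO_{2n+1}(\F_q)$;
\item $\rbar|_{G_{F_v}}$ is tame and $C(n)$-generic for every $v\mid p$; and
\item $W(\rbar)$ contains an obvious weight, or a weight in the lowest alcove.
\end{itemize}
Then
\[
W(\rbar)=\Big\{\bigotimes_{v\mid p}\sigma_v\ \Big|\ \sigma_v\in W^?(\rbar|_{G_{F_v}})\Big\}.
\]
\end{thm}

\begin{rmk}\mbox{}
\begin{enumerate}
\item We have not been able to remove the hypothesis on a starting weight, so in this respect the theorems fall short of the conjecture. The hypothesis holds when $\rbar$ comes from an automorphic representation that is unramified at $p$ and whose weight is small compared with $p$.
\item The genericity condition only excludes bounded neighbourhoods of finitely many affine subspaces. We do not compute $C$. It involves the bound beyond which Lusztig's character formula holds.
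\item Theorem \ref{thm:introglobal} uses Arthur's classification \cite{Art}, and so depends on the twisted weighted fundamental lemma in the same way; see \cite{AGIKMS}. Theorem \ref{thm:introlocal} does not use this classification.
\end{enumerate}
\end{rmk}

\subsection{Methods}
The arguments of \cite{MLM,LLH} have two geometric inputs. One is that potentially crystalline deformation rings $R^\tau$ of tame type $\tau$ are domains. The other is Boixeda Alvarez's description \cite{BA} of the torus fixed points on components of an affine Springer fiber in type $A$. We use neither.

Instead we construct a signed multiplicity $e$ on the cycles in the special fibers of the rings $R^\tau$. It vanishes on the special fiber of \emph{each irreducible component} of $R^\tau$, unless $\tau$ is one of $|W|$ extremal types. Thus $V\mapsto e(M(V))$ kills nearly every Deligne--Lusztig representation, whichever components happen to be automorphic. This determines the functional up to a scalar. Its value on a predicted weight is then, up to that scalar and a sign, the value at $1$ of a nonzero Kazhdan--Lusztig polynomial. The obvious weight is needed only to see that the scalar is not zero.

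The multiplicity $e$ is an equivariant multiplicity for a torus action on a local model. Equivariant localization on such models was used by Feng and Le Hung \cite{FLH} to construct Breuil--M\'ezard cycles, and the comparison of signed multiplicities across tame types appears in \cite{LLH}. Our local models are the analogues for $H$ of those in \cite{MLM}. In place of the approximation argument used there, we give an explicit embedding of the deformation space into its model which does not move the special fiber.

\subsection{Notation}
Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$. Put $k=\overline\F_p$.

Let $G$ be as in Theorem \ref{thm:introlocal} and $\Gamma=G(\F_p)$. Write $\Lambda$ for the weight lattice, $W$ for the Weyl group, $\eta$ for half the sum of the positive roots, and $N$ for their number. The adjoint group $H$ has a maximal torus $S$ with cocharacter lattice $\Lambda$, opposite Borel subgroups $B^\pm=SU^\pm$, and Lie algebra $\fh$. We regard elements of $H$ as matrices through the adjoint representation. Let $h$ be the largest value of $\langle\eta,\alpha^\vee\rangle$. The cyclotomic character has Hodge--Tate weight $1$.

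\section{Preliminaries}

\subsection{The affine Weyl group and genericity}
Let $\tW=\Lambda\rtimes W$, and let $A_0$ be the dominant base alcove, with stabilizer $\Omega\subset\tW$. Let $\tW^+$ (resp.\ $\tW_1$) be the set of elements taking $A_0$ to a dominant (resp.\ restricted) alcove. Put $\tw_h=w_0t_{-\eta}$. The Bruhat order is taken with respect to $A_0$, and
\[
\Adm(\eta)=\{y\mid y\le t_\lambda\text{ for some }\lambda\in W\eta\}.
\]
We write $\sgn(y)$ for the sign of the image of $y$ in $W$. For $\tw\in\tW_1$ and $\tu\in\tW^+$, \cite[Proposition 2.1.6]{MLM} gives
\begin{equation}\label{eq:adm}
(\tw_h\tw)^{-1}w_0\tu\in\Adm(\eta)\iff\tu\le\tw .
\end{equation}

Define $\varphi(t_\nu w)=t_{p\nu}w$. Call $x$ and $\varphi(y)xy^{-1}$ \emph{equivalent}, for $x,y\in\tW$. Let $a_x\in\Lambda\otimes\Q$ be the solution of $pa=x(a)$. Then
\begin{equation}\label{eq:ax}
a_{\varphi(y)xy^{-1}}=y(a_x).
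\end{equation}
Give each simple factor of $\Lambda\otimes\mathbb R$ the invariant Euclidean norm for which short roots have length one. Let $\|\cdot\|$ be the maximum of these norms.

\begin{defn}
We say that $x$ is \emph{regular} if $a_x$ has trivial stabilizer in $\tW$. We say that $x$ is \emph{$C$-generic} if $\|y(a_x)-a_x\|>C/p$ for all $y\ne1$ in $\tW$.
\end{defn}

Until \S\ref{sec:global} we fix a $C$-generic element $z=t_\mu w_z$ with $a_z\in A_0$. All other constants, including those implicit in $O(\cdot)$, depend only on the largest rank of a simple factor of $G$. The constant $C$ is chosen last, large compared with these. This forces $p$ to be large.

We say that $\nu\in\Lambda$ is \emph{near $\mu$}, and that $t_\nu w$ is \emph{near $z$}, if $\|\nu-\mu\|=O(1)$. Put $\epsilon=C/2p$.

\begin{lemma}\label{lem:near}
If $x$ is near $z$, then $x$ is regular and $\epsilon<\langle a_x,\alpha^\vee\rangle<1-\epsilon$ for all $\alpha>0$. If $x$ and $\varphi(y)xy^{-1}$ are both near $z$, then $y=1$.
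\end{lemma}
\begin{proof}
We have $p(a_x-a_z)=x(a_x)-z(a_z)=O(1)$. Now use the genericity of $z$ and \eqref{eq:ax}.
\end{proof}

\subsection{Serre weights}
Let $\chi(\lambda)$ be the Weyl character of highest weight $\lambda$. For $\lambda$ restricted, let $F(\lambda)$ be the restriction to $\Gamma$ of the simple $G$-module of highest weight $\lambda$. These are the Serre weights. For $\tw\in\tW_1$ and $\omega$ near $\mu$, put
\[
F_{(\tw,\omega)}=F(\varphi(\tw)(\omega)-\eta).
\]
By genericity, this weight determines the pair $(\tw,\omega)$. Since $p$ is large, Lusztig's formula \cite{AJS,Fie} holds:
\begin{equation}\label{eq:lusztig}
[F_{(\tw,\omega)}]=\sum_{\tu\in\tW^+,\ \tu\le\tw}(-1)^{\ell(\tw)-\ell(\tu)}P_{w_0\tu,w_0\tw}(1)\,\chi(\varphi(\tu)(\omega)-\eta).
\end{equation}
Each value $P_{w_0\tu,w_0\tw}(1)$ in this sum is a positive integer.

\subsection{Deligne--Lusztig representations}
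For $x=t_\nu w$, let $R(x)=\sgn(w)R_{T_w}^{\theta}$, where $\theta$ is the Teichm\"uller lift of $\nu$ on $T_w(\F_p)$, with the conventions of \cite[\S4.1]{Her}. This virtual character of $\Gamma$ depends only on the equivalence class of $x$. Inequivalent elements give orthogonal characters, and $R(x)$ is irreducible when $x$ is regular \cite{DL}. We write $\Rbar(x)$ for its reduction. The representation $R(t_\nu)$ is a principal series, and $F(\nu)$ occurs in $\Rbar(t_\nu)$.

\begin{prop}\label{prop:DL}\mbox{}
\begin{enumerate}
\item For a virtual $G$-module $V$ with character $\sum V_\nu e^\nu$, we have
\[
[V|_\Gamma]=\frac1{|W|}\sum_{w\in W}\sum_{\nu\in\Lambda}\sgn(w)\,V_\nu\,[\Rbar(t_\nu w)].
\]
\item Let $\sigma=F_{(\tw,\omega)}$ with $\omega$ near $\mu$. Then $\sigma$ occurs in $\Rbar(x)$ for every $x\in t_\omega W\tw_h\tw$.
\item If this $\sigma$ has nonzero coefficient in $\Rbar(x)$ for some $x\in\tW$, then $x$ is equivalent to an element near $z$.
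\end{enumerate}
\end{prop}
\begin{proof}
By \cite{DL}, the averages over $W$ of $R_{T_w}^1$ and of $\sgn(w)R^1_{T_w}$ are the trivial and Steinberg characters. Moreover $f\cdot R^1_{T_w}=R_{T_w}(f|_{T_w})$ if $f(g)$ is a class function of the semisimple part of $g$. This gives (1).

Part (2) belongs to Jantzen's generic decomposition pattern \cite{Jan81}, \cite[\S10.1]{GHS}. These are the representations of which $\sigma$ is an outer constituent in the sense of \cite[\S2.4]{LLH}.

For (3), let $Q$ be the $G$-module extending the $G_1T$-injective hull of $\sigma$ \cite[II.11]{Jan}. It has a baby Verma filtration. Hence $\ch Q=\ch\St\cdot\sum s_\nu e^\nu$, where $s_\nu\ge0$ and each $\nu$ that occurs is $\varphi(y)(\omega)$ for a bounded $y\in\tW$. The projective module $Q|_\Gamma$ therefore lifts to the character $|W|^{-1}\sum_{w,\nu}s_\nu R(t_\nu w)$. Each $t_\nu w$ here is equivalent to an element of $t_\omega Wy$, which is near $z$ and so regular. The projective cover of $\sigma$ is a summand of $Q|_\Gamma$, so its character is a sum of such irreducible characters. Conclude by Brauer reciprocity and orthogonality.
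\end{proof}

\subsection{Tame parameters and predicted weights}
Let $x=t_\nu w$. Choose $f$ with $w^f=1$ and put $m=p^f-1$. Let $\omega_m:I_{\Q_p}\to\cO^\times$ be the character giving the action on $(-p)^{1/m}$. Set
\[
\tau_x=(ma_x)\circ\omega_m:I_{\Q_p}\to S(\cO).
\]
Up to conjugacy this is the type $\tau(w,\nu)$ of \cite{Her,GHS}, and it depends only on the class of $x$. If $x$ is regular, the centralizer of $\tau_x$ is $S$.

A tame $\rhobar:G_{\Q_p}\to H(\F)$ is \emph{$C$-generic} if $\rhobar|_{I_{\Q_p}}$ is conjugate to $\overline\tau_z$ for a $C$-generic $z$. We fix such a $\rhobar$.

\begin{defn}
The set $W^?(\rhobar)$ consists of the weights $F_{(\tw,\omega)}$ such that $z\in t_\omega W\tu$ for some $\tu\in\tW^+$ with $\tu\le\tw$. Such a weight is \emph{obvious} if $\tu=\tw$.
\end{defn}

This is the form given in \cite[\S2.5]{LLH} to the recipe of \cite[Definition 9.2.5]{GHS}. That recipe is stated for groups with connected center, and for other $G$ our set is its restriction along a regular embedding. Note that $\omega$ determines $\tu$. A predicted weight in the lowest alcove has $\tw\in\Omega$, so it is obvious.

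\subsection{Equivariant multiplicities}\label{sec:mult}
We need a formal version of the usual equivariant multiplicities, or multidegrees \cite[Chapter 8]{MS}. Let $\breve\cO=\cO\otimes_{W(\F)}W(k)$ and
\[
P=\breve\cO[[x_1,\dots,x_s]]\subset Q=P[[y_1,\dots,y_t]].
\]
Let $k^\times$ act on $Q$ through Teichm\"uller lifts, with weight $b_i\ne0$ on $x_i$ and trivially on the $y_j$. A stable ideal is closed, so it is generated by eigenvectors. Its associated primes are stable, because $k^\times$ has no proper subgroup of finite index.

Call a quotient $D$ of $Q$ \emph{admissible} if its ideal is stable and $D$ is finite over $P$. If also $\varpi D=0$ and $\dim D\le N$, put
\[
K_D(q)=\sum_i(-1)^i\ch\operatorname{Tor}_i^{P/\varpi}(D,k),\qquad
e(D)=\lim_{q\to1}\frac{(1-q)^NK_D(q)}{\prod_i(1-q^{b_i})}.
\]

\begin{lemma}\label{lem:mult}\mbox{}
\begin{enumerate}
\item The limit exists, and $e(D)=\sum_{\dim D/\fp=N}\lgth(D_\fp)\,e(D/\fp)$.
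\item If $\dim D=N$ and every $x_i$ with $b_i<0$ vanishes in $D$, then $e(D)>0$.
\item Let $D$ be admissible, $\breve\cO$-flat and of dimension $N+1$. If $D/(x_1,\dots,x_s)$ is killed by a power of $p$, then $e(D/\varpi)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Laurent polynomial $K_D$ makes sense for finite equivariant modules and is additive. It is unchanged on passing to the associated graded module for the maximal ideal, and then to an initial module. A monomial module is filtered by shifted coordinate rings of coordinate subspaces, for which $K$ is given by a Koszul complex. Thus $(1-q)^{s-\dim D}$ divides $K_D$. So $e$ exists, is additive, is invariant under shifts, and vanishes in dimension less than $N$. Filtering $D$ by shifts of quotients by stable primes gives (1).

In (2), the quotient $K_D/\prod(1-q^{b_i})$ is the Hilbert series of an $N$-dimensional finite module over a positively graded polynomial ring. Its leading coefficient at $q=1$ is positive.

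In (3), take a finite equivariant free resolution of $D$ over $P$. By flatness it computes $K_{D/\varpi}$. It becomes exact after setting all $x_i=0$ and inverting $p$. Hence $K_{D/\varpi}=0$.
\end{proof}

\section{Local deformation rings}

Let $R^\square$ be the lifting ring of $\rhobar$. Let $R^x$ be its reduced $\cO$-flat quotient parametrizing potentially semistable lifts with Hodge--Tate cocharacter $\eta$ and inertial type $\tau_x$. It is zero or equidimensional of dimension $1+\dim H+N$ \cite{BG}. Let $\cP\subset\Spec R^\square$ be the set of minimal primes of all the rings $R^x/\varpi$. Functions on $\cP$ extend linearly to cycles. This section proves the following theorem.

\begin{thm}\label{thm:local}\mbox{}
\begin{enumerate}
\item If $R^x\ne0$, then $x$ is equivalent to an element near $z$. If $x$ is itself near $z$, then $x^{-1}z\in\Adm(\eta)$.
\item Fix $\lambda_0\in W\eta$. There is a function $e:\cP\to\Q$ with the following properties for all $x$ near $z$.
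\begin{enumerate}
\item If $x^{-1}z\notin\{t_\lambda\mid\lambda\in W\eta\}$, then $e([R^x/(\fq,\varpi)])=0$ for every minimal prime $\fq$ of $R^x$.
\item If $x^{-1}z=t_{\lambda_0}$, then $e(\fp)>0$ for every minimal prime $\fp$ of $R^x/\varpi$.
\end{enumerate}
\end{enumerate}
\end{thm}

\subsection{Breuil--Kisin modules}
Let $G_\infty$ be the absolute Galois group of $\Q_p((-p)^{1/p^\infty})$. Let $v$ be a variable, put $E=v+p$, and let $\varphi(v)=v^p$.

We use Fontaine's equivalence in the following form. Let $R$ be a finite local $\cO$-algebra and $X\in H(R((v)))$. The equation $\varphi(Y)=XY$ has a solution over the period ring $\cO_{\widehat{\mathcal E^{\rm ur}}}\otimes R$, unique up to right multiplication by $H(R)$. Then $\rho_{X,Y}(g)=Y^{-1}g(Y)$ is a representation $G_\infty\to H(R)$. Two pairs give the same representation exactly when they are related by a \emph{gauge transformation}
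\[
(X,Y)\mapsto(\varphi(g)Xg^{-1},gY),\qquad g\in H(R((v))).
\]
For complete local rings we pass to the limit.

For $x=t_\nu w$ put $\dot x=v^\nu\dot w$, where $\dot w\in N_H(S)(\cO)$ lifts $w$. The matrix $\dot x$ gives a tame representation whose restriction to inertia is $\tau_x$. Changing $\dot w$ changes the image of Frobenius by an arbitrary element of $S$. We choose $\dot z$ and $Y_0$ so that $\rhobar|_{G_\infty}=\rho_{\dot z,Y_0}$.

Let $\cI(R)$ and $\cI_1(R)$ be the subgroups of $H(R[[v]])$ whose values at $v=0$ lie in $B^-$ and $U^-$ respectively. Let $\Gr$ be the affine Grassmannian over $\Qbar$ at the point $E=0$, and $\Gr^\eta$ its stratum of type $\eta$. The action of $H(\Qbar[[E]])$ on $\Gr^\eta$ factors through reduction modulo $E^{h+1}$. For $a=a_x$, define
\[
\mathcal F_x=(1-E/p)^{a}\,H\cdot E^\eta\subset\Gr^\eta .
\]
This is an $S$-stable projective variety of dimension $N$.

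We first isolate an estimate. Let $x=t_\nu w$ be near $z$, put $a=a_x$, and let $u=v^{1/m}$. Let $R$ be an $\cO$-flat complete local Noetherian ring. Suppose that $A\in H(R[[v]][1/E])$ satisfies
\begin{equation}\label{eq:height}
E^hA^{\pm1}\in\Mat(R[[v]]),\qquad A(0)\in B^-(R[1/p]).
\end{equation}
Let $c\in S(R[1/p])$ be the torus part of $A(0)$. Put
\[
A'=v^{-a}Av^a,\quad \Phi(y)=(\dot wc)^{-1}\varphi(y)(\dot wc),\quad
g_i=v^ac\,\Phi^i(A'^{-1}c)\,c^{-1}v^{-a}.
\]
The identity $pa=\nu+wa$ shows that $g_i$ involves only integral powers of $v$.

\begin{lemma}\label{lem:estimate}
The product $g_1g_2\cdots$ converges modulo $vE^{h+1}$ to an element $g(A)\in H(R[v]/(vE^{h+1}))$ with $g(A)\equiv1\bmod pv$.
\end{lemma}
\begin{proof}
We have $A^{-1}c\in\cI_1(R[1/p])$. By Lemma \ref{lem:near} and the Iwahori factorization, $A'^{-1}c-1$ vanishes to order at least $\epsilon$ in $v$. Also $p^hc^{\pm1}$ is integral, and conjugation by $v^a$ lowers orders by less than $2$. Hence
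\[
g_i-1\in p^{-2ih}\,\varphi^i(E)^{-h}\,v^{\lceil p^i\epsilon\rceil-2}\Mat(R[[v]]).
\]
Modulo $vE^{h+1}$ we have $v^j\in p^{j-h-1}vR[v]$ for $j>h$. In particular $\varphi^i(E)$ is $p$ times a unit. So $g_i$ is integral modulo $vE^{h+1}$, and $g_i\equiv1\bmod p^{n_i}v$ with $n_i\ge p^i\epsilon-O(i)$. Since $p\epsilon=C/2$ is large, the $n_i$ are positive and tend to infinity.
\end{proof}

\begin{lemma}\label{lem:BK}
Suppose that $a=a_x\in\overline A_0$. Let $\rho$ be a point of $R^x$ over the integers $\cO'$ of a finite extension. After enlarging $\cO'$, we can write $\rho|_{G_\infty}=\rho_{X,Y}$ with $X=\dot xA$ in such a way that:
\begin{enumerate}
\item $E^h(v^{-a}Av^a)^{\pm1}\in\Mat(\cO'[[u]])$;
\item if $x$ is near $z$, then $A$ satisfies \eqref{eq:height}, its class $[A]$ lies in $\Gr^\eta$, and $g(A)^{-1}[A]\in\mathcal F_x$.
\end{enumerate}
The properties in (2) persist under gauge transformations by $\cI(\cO')$.
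\end{lemma}
\begin{proof}
The representation $\rho$ is semistable over $K=\Q_{p^f}((-p)^{1/m})$. Apply Kisin's functor over $K$ to the representations of $H$ composed with $\rho$ \cite{Kis06}, \cite[\S1.2]{Kis10}. The result is a tensor functor to projective modules over $W(\F_{p^f})[[u]]\otimes\cO'$. These carry a Frobenius and a semilinear action of $\mathrm{Gal}(K/\Q_p)$. The functor is exact away from the closed points, so it defines an $H$-torsor there. The torsor extends over the closed points by \cite[Th\'eor\`eme 6.13]{CTS}.

Restrict to the factor given by the chosen embedding of $\F_{p^f}$. Compose $\varphi$ with the inverse of the Frobenius element of $\mathrm{Gal}(K/\Q_p)$ that fixes $u$, so that it preserves this factor. We get a torsor over $\cO'[[u]]$ with an action of inertia. At $u=0$, after inverting $p$, this is the action on $D_{\rm st}$, which is $\tau_x$. Since $p\nmid m$, there is a trivialization $\beta$ on which inertia acts by $\tau_x$.

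Write $\varphi(\beta)=\beta(\dot wA')^{-1}$. The Hodge--Tate weights lie in $[-h,h]$, so $E^hA'^{\pm1}$ is integral. The trivialization $\beta v^{-a}$ of the \'etale $\varphi$-torsor is fixed by inertia. It gives the matrix
\[
X=v^{pa}\dot wA'v^{-a}=\dot x\,v^aA'v^{-a}.
\]
This proves (1).

Now let $x$ be near $z$. Over $\Qbar((v))$, the integrality of $v^{-a}Av^a$ says that $A$ lies in the Iwahori subgroup. This gives \eqref{eq:height}, and $A'(0)=c$. The monodromy operator commutes with $\tau_x$, so it vanishes.

By the construction in \cite[\S1.2]{Kis06}, there is an $H$-valued meromorphic function $\Xi$ on the open unit disc, with $\Xi(0)=1$, such that Frobenius is constant in the trivialization $\beta\Xi$. It is regular away from the zeros of the $\varphi^i(E)$ for $i\ge0$. At a zero of $E$, the Breuil--Kisin lattice is the modification of the constant lattice by the Hodge filtration. In formulas,
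\[
A'=\dot w^{-1}\varphi(\Xi)\dot w\cdot c\,\Xi^{-1},\qquad
\Xi^{-1}\in H(\Qbar)\,E^\eta\,H(\Qbar[[E]]).
\]
Put $g=v^a\dot w^{-1}\varphi(\Xi)\dot wv^{-a}$, which is regular on $|v|\le|p|$. Near a zero of $E$, the function $v^a$ is $(1-E/p)^a$ times a constant in $S$. So $g^{-1}[A]\in\mathcal F_x$.

Iterating $\Xi=A'^{-1}c\,\Phi(\Xi)$ writes $g$ as $g_1\cdots g_j$ times a conjugate of $\varphi^{j+1}(\Xi)$. The conjugating constants have denominators $p^{O(j)}$, so this last factor tends to $1$ on $|v|\le|p|$. Thus $g\equiv g(A)\bmod E^{h+1}$, proving (2). Finally, a gauge transformation by $\cI(\cO')$ is just another choice of $\beta$.
\end{proof}

The next argument uses the fixed point of Frobenius on a building, as in \cite{PR}.

\begin{prop}\label{prop:shape}
Theorem \ref{thm:local}(1) holds. If $x$ is near $z$, then in Lemma \ref{lem:BK} we may assume that $(X,Y)$ reduces to $(\dot z,Y_0)$.
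\end{prop}
\begin{proof}
By \eqref{eq:ax} we may assume that $a_x\in\overline A_0$. Let $\F'$ be the residue field of $\cO'$. The reduction $(\overline X,\overline Y)$ is the transform of $(\dot z,Y_0)$ by some $g\in H(\F'((v)))$.

Consider the building of $H$ over $\F'((v))$, one simple factor at a time. Identify its standard apartment with $\Lambda\otimes\mathbb R$ so that $\dot x$ acts as $x$. Then $\cI$ corresponds to $A_0$. Frobenius induces a self-map of the building that multiplies distances by $p$.

The map $b\mapsto\overline X^{-1}\varphi(b)$ fixes $ga_z$. It sends $a_x$ to $\overline A^{-1}a_x$, which is at distance $O(1)$ from $a_x$ by Lemma \ref{lem:BK}(1). Therefore
\[
p\cdot d(a_x,ga_z)\le d(a_x,ga_z)+O(1).
\]
By genericity, $a_x$ lies in the open alcove $gA_0$. So $gA_0=A_0$, and $g\in\cI\dot\delta$ for some $\delta\in\Omega$. Moreover $\|\delta^{-1}a_x-a_z\|=O(1/p)$, so $\varphi(\delta)^{-1}x\delta$ is near $z$.

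If $x$ is near $z$, then $\delta=1$ by Lemma \ref{lem:near}. Transforming by a lift of $g^{-1}$ to $\cI(\cO')$ gives the second assertion.

By Lemma \ref{lem:BK}(2), $A$ now defines an $\cO'$-point of the Pappas--Zhu local model of Iwahori level for $\eta$. The special fiber of that model is the union of the Schubert cells indexed by $\Adm(\eta)$ \cite[Theorem 9.3]{PZ}. Since $\overline A=\dot x^{-1}\dot z$, we get $x^{-1}z\in\Adm(\eta)$.
\end{proof}

\subsection{A chart common to all types}
Fix a constant $b$ such that $(vE)^b(\dot z^{-1}\dot xA)^{\pm1}$ is integral whenever $x^{-1}z\in\Adm(\eta)$ and $A$ satisfies \eqref{eq:height}. Let $\cU$ be the affine $\cO$-scheme of finite type whose $R$-points are the $n\in H(R[v,1/vE])$ such that
\begin{itemize}
\item the entries of $(vE)^bn^{\pm1}$ are polynomials of degree at most $2b$; and
\item $n(\infty)\in U^+$.
\end{itemize}
The torus $S$ acts on $\cU$ by conjugation. A hat will denote completion at the identity of the special fiber. Put $\cV=\widehat\cU\times\widehat S$, and identify $(n,s)\in\cV$ with the matrix $X=\dot zns$.

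Let $L^-(R)=\{n\in H(R[v^{-1}])\mid n(\infty)\in B^+\}$. For Artinian $R$, the set $\cV(R)$ consists of the lifts $X\in\dot zL^-(R)$ of $\dot z$ for which $(vE)^b(\dot z^{-1}X)^{\pm1}$ is integral.

\begin{lemma}\label{lem:gauge}
Let $R$ be Artinian and let $X\in H(R((v)))$ lift $\dot z$. In what follows, $n$, $\kappa$ and $g$ are trivial modulo $\fm_R$.
\begin{enumerate}
\item We can write $X=\dot zn\kappa$ uniquely with $n\in L^-(R)$ and $\kappa\in\cI_1(R)$.
\item There is $g\in\cI_1(R)$ with $\varphi(g)Xg^{-1}\in\dot zL^-(R)$. It can be chosen to lift a given solution over a quotient of $R$.
\item If $g\in H(R((v)))$, and both $X$ and $\varphi(g)Xg^{-1}$ lie in $\cV(R)$, then $g\in\widehat S(R)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Give $v^j\fh_{\alpha^\vee}$ the degree $j-\langle a_z,\alpha^\vee\rangle$, and give $v^j\operatorname{Lie}S$ the degree $j$. Then $\operatorname{Lie}\cI_1$ is the part of positive degree and $\operatorname{Lie}L^-$ is the part of nonpositive degree. Nonzero degrees have absolute value greater than $\epsilon$. The operator $\Theta=\operatorname{Ad}(\dot z^{-1})\varphi$ multiplies degrees by $p$.

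We induct along small extensions. Part (1) follows from the decomposition by degree. A transformation by $1+\gamma$, with coefficients in the kernel of a small extension, multiplies $X$ on the right by $1+\Theta\gamma-\gamma$. Since $\Theta-1$ is bijective in positive degrees, (2) follows.

For (3), after adjusting by an element of $\widehat S$ we may assume that $g=1+\gamma$. Then $\Theta\gamma-\gamma$ is concentrated in degrees between $-2b-1$ and $0$. So $\gamma$ has no terms of positive degree. A lowest term of negative degree in $\gamma$ would produce a term of degree less than $-p\epsilon<-2b-1$. Hence $\gamma\in\operatorname{Lie}S$.
\end{proof}

\begin{prop}\label{prop:chart}
There are closed formal subschemes $\Spf R_0\subset\Spf R^\square$ and $\cV_0\subset\cV$, and formally smooth maps
\[
\Spf R_0\longleftarrow\cW\longrightarrow\cV_0,
\]
with the following property. For each $x$ with $x^{-1}z\in\Adm(\eta)$, the ring $R^x$ is a quotient of $R_0$. Its preimage in $\cW$ is the preimage of a closed formal subscheme $\cV_x\subset\cV_0$. Every $\overline\Z_p$-point $X=\dot xA$ of $\cV_x$ satisfies Lemma \ref{lem:BK}(2).
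\end{prop}
\begin{proof}
Let $\cV^\square$ classify pairs $(X,Y)$ lifting $(\dot z,Y_0)$ with $X\in\cV$. It is an $\widehat H$-torsor over $\cV$. Let $\cW\subset\Spf R^\square\times\cV^\square$ be the closed locus where $\rho|_{G_\infty}=\rho_{X,Y}$.

The group $\widehat S$ acts freely on $\cW$ by gauge transformations. By Lemma \ref{lem:gauge}(3), the map $\cW/\widehat S\to\Spf R^\square$ is a monomorphism, hence a closed immersion. This defines $R_0$.

The map $\cW\to\cV^\square$ is also a closed immersion. For this we need restriction to $G_\infty$ to be injective on $Z^1(G_{\Q_p},\fh)$. The two groups have the same invariants, since $\rhobar$ is tame. Over an unramified extension of degree prime to $p$, the module $\fh$ is a sum of characters. None of them is cyclotomic, by Lemma \ref{lem:near}. For such characters restriction is injective on $H^1$ \cite[Lemma 5.4.2]{GLS}, as required. The image of $\cW$ is $\widehat H$-stable, so it descends to some $\cV_0\subset\cV$.

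By Proposition \ref{prop:shape} and Lemma \ref{lem:gauge}(2), each $\overline\Z_p$-point of $R^x$ lifts to a point of $\cW$ satisfying Lemma \ref{lem:BK}(2). All other lifts differ from it by $\widehat S\subset\cI$. Since $R^x$ is reduced and flat, it is a quotient of $R_0$. Its preimage in $\cW$ is $\widehat H$-stable, so it descends to $\cV_x$.
\end{proof}

In particular $\cV_x$ is reduced, $\cO$-flat, and empty or of pure dimension $1+N+\dim S$. The diagram matches the irreducible components of $R^x$ and $\cV_x$, and the cycles of their special fibers. This matching does not depend on $x$.

\subsection{Local models}
Let $x^{-1}z\in\Adm(\eta)$. Consider the points $n$ of the generic fiber of $\cU$ for which $A=\dot x^{-1}\dot zn$ satisfies
\begin{equation}\label{eq:model}
A\text{ is regular at }v=0\text{ with }A(0)\in B^-,\qquad [A]\in\mathcal F_x .
\end{equation}
These conditions are closed and $S$-stable. Let $\cM_x\subset\cU$ be the reduced closure of this locus. For $\lambda\in W\eta$, let $B_\lambda=SU_\lambda$ be the Borel subgroup for which $\lambda$ is dominant.

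\begin{lemma}\label{lem:model}\mbox{}
\begin{enumerate}
\item The generic fiber of $\cM_x$ has dimension at most $N$.
\item If it has a point $n$ with values in $S$, then $x^{-1}z=t_\lambda$ for some $\lambda\in W\eta$.
\item If $x^{-1}z=t_\lambda$ with $\lambda\in W\eta$, then every point $n$ of $\cM_x$ has values in $B_\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $n_1$ and $n_2$ give the same point of $\mathcal F_x$. Then $n_1^{-1}n_2$ is regular on $\mathbb P^1$, with value in $B^-$ at $0$ and in $U^+$ at $\infty$. So it equals $1$.

(2) Such a point is $n=(E/v)^\lambda$ for some $\lambda\in\Lambda$. The second condition in \eqref{eq:model} gives $\lambda\in W\eta$, and the first gives $x^{-1}z=t_\lambda$.

(3) It suffices to treat $\Qbar$-points. Here $E^{-\lambda}A$ lies in $H(\Qbar[E^{-1}])$, with value $b_\infty\in B^+$ at infinity. Let $L^{--}$ be the kernel of evaluation at infinity on this group. Then $[A]$ lies in the big cell $E^\lambda L^{--}$ of $\Gr$.

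A cocharacter of $S$ times loop rotation contracts this cell to $E^\lambda$. The orbit $U_\lambda(\Qbar[[E]])E^\lambda$ is open in the closure of $\Gr^\eta$, and its complement is closed and stable under the cocharacter. So $[A]$ lies in this orbit. By uniqueness of representatives in the big cell, $A=\upsilon E^\lambda b_\infty$ with $\upsilon\in U_\lambda(\Qbar[E^{\pm1}])$.

Write the value of $\upsilon$ at $v=0$ as $\upsilon^-\upsilon^+$ with $\upsilon^\pm\in U_\lambda\cap U^\pm$. Since $A(0)\in B^-$, we get $\upsilon^+p^\lambda b_\infty\in B^-\cap B^+=S$. Thus $b_\infty\in B_\lambda$, and so $A$ and $n$ have values in $B_\lambda$.
\end{proof}

\begin{prop}\label{prop:straighten}
There is a closed immersion $\Psi:\cV_x\to\widehat\cM_x\times\widehat S\subset\cV$ which agrees modulo $p$ with the inclusion $\cV_x\subset\cV$.
\end{prop}
\begin{proof}
Let $R$ be the ring of $\cV_x$ and $X=\dot xA$ its universal point. The conditions \eqref{eq:height} hold at all $\overline\Z_p$-points, hence over $R$. Lemma \ref{lem:estimate} therefore gives $g(A)$. Since $H$ is smooth, $g(A)$ lifts to some $g\in H(R[[v]])$ with $g\equiv1\bmod pv$.

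Put $X^\sharp=\dot xg^{-1}A$. By Lemma \ref{lem:gauge}(1) and the choice of $b$, we can write
\[
X^\sharp=\dot zns\kappa,\qquad(n,s)\in\cV(R),\quad\kappa\in\cI_1(R).
\]
Let $\Psi$ be the map given by $(n,s)$. As $X^\sharp\equiv X\bmod p$, it agrees with the inclusion modulo $p$. It is therefore a closed immersion.

At each $\overline\Z_p$-point, $g^{-1}A$ satisfies \eqref{eq:model} by Proposition \ref{prop:chart}. These conditions are invariant under right multiplication by $s\kappa$, so $n\in\cM_x$. Since $R$ is reduced and flat, $\Psi$ factors through $\widehat\cM_x\times\widehat S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}(2)]
Extend scalars to $\breve\cO$. Take as coordinates on $\widehat\cU$ the coefficients of the entries of $(vE)^b(n^{\pm1}-1)$ in a basis of weight vectors. Let $k^\times$ act through $\lambda_0$, with the sign for which the coordinates not vanishing on $B_{\lambda_0}$ have nonnegative weight. We are then in the setting of \S\ref{sec:mult}.

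Since $\lambda_0$ is regular, a point at which all coordinates of nonzero weight vanish has values in $S$. In the special fiber such a point lies in $S(k[v^{-1}])$ and has value $1$ at infinity, so it is $1$. Hence every stable closed subscheme of $\widehat\cU$ is admissible.

Let $Z$ be an irreducible component of $\cV_x$. By Lemma \ref{lem:model}(1) and a comparison of dimensions, $\Psi(Z)=Z'\times\widehat S$ for an irreducible component $Z'$ of $\widehat\cM_x$ of dimension $N+1$. This $Z'$ is stable under $k^\times$. Because $\Psi$ is the inclusion modulo $p$,
\[
Z_k=Z'_k\times\widehat S_k
\]
as closed subschemes of $\cV_k$.

It follows that each $\fp\in\cP$ corresponds under Proposition \ref{prop:chart} to $C_\fp\times\widehat S_k$, where $C_\fp$ is a nonzero effective stable cycle of dimension $N$ on $\widehat\cU_k$. This cycle does not depend on the choice of $x$. Define $e(\fp)=e(C_\fp)$.

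In case (a), Lemma \ref{lem:model}(2) shows that the generic fiber of $Z'$ has no fixed point. So $e(Z'_k)=0$ by Lemma \ref{lem:mult}(3), and (a) follows from Lemma \ref{lem:mult}(1). In case (b), apply Lemmas \ref{lem:model}(3) and \ref{lem:mult}(2).
\end{proof}

\section{Patching functors}

\subsection{The axioms}
The following is a weak form of the notions in \cite[\S4]{GHS} and \cite[\S6]{MLM}. It imposes no condition on ranks, or on which components lie in the support.

\begin{defn}\label{def:patch}
Let $R_\infty=R^\square[[y_1,\dots,y_d]]$ for some $d\ge0$. A \emph{patching functor} for $\rhobar$ is an exact $\cO$-linear functor $M$ from finitely generated $\cO[\Gamma]$-modules to finitely generated $R_\infty$-modules such that:
\begin{enumerate}
\item if $x$ is regular or a translation, and $R(x)^\circ$ is a lattice in $R(x)$, then $M(R(x)^\circ)$ is supported on $\Spec R^x[[y_1,\dots,y_d]]$;
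\item for each Serre weight $\sigma$, the module $M(\sigma)$ is zero or has dimension $\dim H+N+d$.
\end{enumerate}
Let $W_M$ be the set of Serre weights $\sigma$ with $M(\sigma)\ne0$.
\end{defn}

\subsection{Weight elimination}
We follow the argument of \cite{LLL,Enns}, in the combinatorial form of \cite[\S2.5]{LLH}.

\begin{thm}\label{thm:WE}
We have $W_M\subset W^?(\rhobar)$. Moreover, every obvious weight occurs in $\Rbar(x)$ for some $x$ with $x^{-1}z=t_\lambda$ and $\lambda\in W\eta$.
\end{thm}
\begin{proof}
Let $\sigma=F(\nu)\in W_M$. It occurs in $\Rbar(t_\nu)$, so $R^{t_\nu}\ne0$ by exactness. By Theorem \ref{thm:local}(1), the point $a_{t_\nu}=\nu/(p-1)$ is within $O(1/p)$ of the orbit $\tW a_z$. Hence $\sigma=F_{(\tw,\omega)}$ with $\omega$ near $\mu$.

Write $z=t_\omega w\tu$ with $w\in W$ and $\tu\in\tW^+$. Put $x=t_\omega ww_0\tw_h\tw$. By Proposition \ref{prop:DL}(2), $\sigma$ occurs in $\Rbar(x)$, so $R^x\ne0$. Theorem \ref{thm:local}(1) now gives
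\[
x^{-1}z=(\tw_h\tw)^{-1}w_0\tu\in\Adm(\eta).
\]
By \eqref{eq:adm} we have $\tu\le\tw$, so $\sigma\in W^?(\rhobar)$.

For an obvious weight, the same choice of $x$ gives $x^{-1}z=\tw^{-1}t_\eta\tw$.
\end{proof}

\subsection{Existence of weights}
The next proposition is purely representation theoretic.

\begin{prop}\label{prop:functional}
Let $e$ be a $\Q$-valued additive function on finite $\F[\Gamma]$-modules. Assume that
\begin{itemize}
\item $e(\sigma)=0$ for every Serre weight $\sigma\notin W^?(\rhobar)$; and
\item $e(\Rbar(x))=0$ if $x$ is near $z$ and $x^{-1}z\notin\{t_\lambda\mid\lambda\in W\eta\}$.
\end{itemize}
Put $e_0=e(F(\mu-\eta))$. If $F_{(\tw,\omega)}\in W^?(\rhobar)$ and $z\in t_\omega W\tu$ with $\tu\in\tW^+$, then
\[
e(F_{(\tw,\omega)})=\pm\,e_0\,P_{w_0\tu,w_0\tw}(1).
\]
\end{prop}
\begin{proof}
Put $\psi(x)=e(\Rbar(x))$ for all $x\in\tW$. By Proposition \ref{prop:DL}(3) and the two hypotheses, $\psi$ is supported on the equivalence classes of the elements $zt_{-s\eta}$ with $s\in W$.

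We first compute $\psi$ on these classes. Let $\Delta=\sum_w\sgn(w)e^{w\eta}$. Put $\nu=\mu-w_zs\eta$, so that $zt_{-s\eta}=t_\nu w_z$. By the Weyl character formula,
\[
\sum_{w\in W}e^{w\nu}=\sum_{w\in W}\sgn(w)\,\chi(\nu+w\eta-\eta).
\]
Apply $e$ to both sides. The characters on the right are those of the lowest alcove weights $F_{(1,\nu+w\eta)}$. Such a weight lies in $W^?(\rhobar)$ only if $\nu+w\eta=\mu$, that is, $w=w_zs$. So the right side gives $\sgn(w_zs)e_0$.

By Proposition \ref{prop:DL}(1) and the invariance of $\psi$ under $W$-conjugation, the left side gives $\sum_w\sgn(w)\psi(t_\nu w)$. By Lemma \ref{lem:near} only $w=w_z$ contributes. Therefore
\[
\psi(zt_{-s\eta})=\sgn(s)\,e_0 .
\]

Define $\delta:\tW\to\{0,\pm1\}$ by $\delta(\varphi(y)zy^{-1})=\sgn(y)$, and $\delta=0$ outside the class of $z$. This is well defined because $z$ is regular. We claim that
\[
\psi(x)=e_0\sum_{s\in W}\sgn(s)\,\delta(xt_{s\eta})\qquad\text{for all }x\in\tW .
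\]
Indeed, both sides are constant on equivalence classes. Both vanish outside the classes of the $zt_{-s\eta}$, and they agree on these elements by Lemma \ref{lem:near}.

Substitute this into Proposition \ref{prop:DL}(1). For any virtual $G$-module $V$ we obtain
\[
e(V)=\frac{e_0}{|W|}\sum_{w\in W}\sum_{\kappa\in\Lambda}(\Delta\cdot\ch V)_\kappa\,\delta(t_\kappa w).
\]
For $V=\chi(\lambda-\eta)$ we have $\Delta\cdot\ch V=\sum_s\sgn(s)e^{s\lambda}$. Also $\delta(t_{s\lambda}w)=\sgn(s)\delta(t_\lambda s^{-1}ws)$. Hence
\[
e(\chi(\lambda-\eta))=e_0\sum_{w\in W}\delta(t_\lambda w).
\]

Now let $\lambda=\varphi(y)(\omega)$ with $y\in\tW^+$ and $y\le\tw$. Then $\varphi(y)^{-1}t_\lambda Wy=t_\omega Wy$, and the elements of this set are near $z$. By Lemma \ref{lem:near}, the last sum is $\sgn(y)$ if $z\in t_\omega Wy$, and zero otherwise. The first case occurs exactly when $y=\tu$. Thus exactly one term of \eqref{eq:lusztig} contributes to $e(F_{(\tw,\omega)})$, and it has the stated value.
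\end{proof}

\begin{thm}\label{thm:main}
If $W_M$ contains an obvious weight, then $W_M=W^?(\rhobar)$.
\end{thm}
\begin{proof}
Let $\sigma_0\in W_M$ be obvious. By Theorem \ref{thm:WE}, it occurs in $\Rbar(x_0)$ for some $x_0$ with $x_0^{-1}z=t_{\lambda_0}$ and $\lambda_0\in W\eta$. Let $e:\cP\to\Q$ be the function attached to $\lambda_0$ in Theorem \ref{thm:local}. For a finite $\F[\Gamma]$-module $V$, set
\[
e(V)=\sum_{\fp\in\cP}\lgth\big(M(V)_{\fp R_\infty}\big)\,e(\fp).
\]
The set $\cP$ is finite, and the lengths are finite by the second axiom. So this is an additive function of $V$.

It vanishes on weights outside $W^?(\rhobar)$ by Theorem \ref{thm:WE}. Let $x$ be near $z$ and put $M_x=M(R(x)^\circ)$. This module is $\cO$-flat by exactness, and is supported on $R^x[[y_1,\dots,y_d]]$. Specialization of cycles gives
\[
e(\Rbar(x))=\sum_\fq\lgth\big((M_x)_{\fq R_\infty}\big)\,e([R^x/(\fq,\varpi)]),
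\]
where $\fq$ runs over the minimal primes of $R^x$. By Theorem \ref{thm:local}(2)(a), the hypotheses of Proposition \ref{prop:functional} hold.

The module $M(\sigma_0)$ is supported on the special fiber of $R^{x_0}[[y_1,\dots,y_d]]$ and has the same dimension as that fiber. So $e(\sigma_0)>0$ by Theorem \ref{thm:local}(2)(b). Proposition \ref{prop:functional} shows first that $e_0\ne0$, and then that $e(\sigma)\ne0$ for every $\sigma\in W^?(\rhobar)$. In particular $M(\sigma)\ne0$.
\end{proof}

\section{Automorphic forms on definite symplectic groups}\label{sec:global}

\subsection{Setup}
Let $F$ be a totally real field of even degree in which $p$ splits completely. Let $\mathbf G/F$ be the inner form of $\Sp_{2n}$ that is compact at infinity and split at every finite place. In this section $v$ denotes a place of $F$. We apply the preceding results to
\[
G=\prod_{v\mid p}\Sp_{2n},\qquad H=\prod_{v\mid p}\SO_{2n+1}.
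\]

Let $K_1$ be the kernel of $G(\Z_p)\to\Gamma$. For a compact open subgroup $U\subset\mathbf G(\mathbb A_F^{\infty,p})$, let $\mathcal S(U,A)$ be the $\Gamma$-module of $A$-valued functions on $\mathbf G(F)\backslash\mathbf G(\mathbb A_F^\infty)/UK_1$.

A continuous $\rbar:G_F\to\SO_{2n+1}(\F)$ determines a maximal ideal $\fm$ of the unramified Hecke algebra, through the Satake isomorphism. Put $\rhobar=(\rbar|_{G_{F_v}})_{v\mid p}$. Define $W(\rbar)$ to be the set of Serre weights $\sigma$ such that $\operatorname{Hom}_\Gamma(\sigma,\mathcal S(U,\F))_\fm\ne0$ for some $U$.

\begin{prop}\label{prop:galois}
Assume that $\rbar$ is absolutely irreducible in $\GL_{2n+1}$. Let $\pi$ be an automorphic representation contributing to $\mathcal S(U,\cO)_\fm$. Then $\pi$ has an associated lift $r_\pi:G_F\to\SO_{2n+1}(\overline\Z_p)$ of $\rbar$ with the following properties.
\begin{enumerate}
\item Complex conjugations have trace $\pm1$.
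\item If $\pi_v$ is a subquotient of a principal series, then the Weil--Deligne representation of $r_\pi$ at $v$ has semisimplification given by the inducing character.
\item At $p$, the lift $r_\pi$ is potentially semistable with Hodge--Tate cocharacter $\eta$. If $x$ is regular or a translation, and $\pi_p$ contains a constituent of $R(x)$, then its inertial type is $\tau_x$.
\end{enumerate}
\end{prop}
\begin{proof}
By \cite{Art,Tai19}, $\pi$ has an Arthur parameter, and each $\pi_v$ lies in the corresponding local packet. The cuspidal constituents of the parameter are self-dual, and regular algebraic up to twist. So they have Galois representations satisfying local-global compatibility at all finite places \cite{Car12,Car14}. Since $\rbar$ is irreducible, the parameter is a single cuspidal representation of $\GL_{2n+1}$. This gives $r_\pi$ and its Hodge--Tate cocharacter.

Part (1) is \cite{Tai16}. Part (2), and the case of translations in (3), follow because Arthur's correspondence is compatible with cuspidal support \cite{Xu}.

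Let $x$ be regular. Then $R(x)$ is Harish-Chandra induced from a cuspidal Deligne--Lusztig representation of a Levi subgroup. The cuspidal support of $\pi_p$ is a depth zero supercuspidal representation containing the latter \cite{MP}. On each general linear factor, the inertial parameter is the semisimple element dual to the Deligne--Lusztig datum. The same holds on the symplectic factor by \cite{LS}. These semisimple elements together give $\tau_x$ \cite[\S9.2]{GHS}.
\end{proof}

\subsection{The main result}

\begin{thm}\label{thm:global}
There is a constant $C(n)$ with the following property. Assume that, for some subfield $\F_q\subset\F$, the image of $\rbar$ lies in $\SO_{2n+1}(\F_q)$ and contains its commutator subgroup. Assume that $\rhobar$ is tame and $C(n)$-generic. Then:
\begin{enumerate}
\item $W(\rbar)\subset W^?(\rhobar)$;
\item if $W(\rbar)$ contains an obvious weight or a weight in the lowest alcove, then $W(\rbar)=W^?(\rhobar)$.
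\end{enumerate}
\end{thm}
\begin{proof}
Fix $U$ with $\mathcal S(U,\F)_\fm\ne0$. By Theorems \ref{thm:WE} and \ref{thm:main}, it suffices to construct a patching functor whose weights are those of $\rbar$ at level $U$. We use the Taylor--Wiles--Kisin method, keeping the action of $\Gamma$ as in \cite[\S2]{CEGGPS}. For Taylor--Wiles places and the associated level structures on a general split group, see \cite{BHKT,Whi}. We check the inputs.

Put $\mathfrak g=\mathfrak{so}_{2n+1}$. For large $p$, the image of $G_{F(\zeta_p)}$ contains the perfect group $\Omega_{2n+1}(\F_q)$. It acts absolutely irreducibly on $\mathfrak g$ and on the standard representation. It has no $H^1$ with coefficients in $\mathfrak g$, and it contains elements with $2n+1$ distinct eigenvalues. Also $\zeta_p$ does not lie in the field cut out by $\rbar$, because the abelianization of the image has order at most two.

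Let $\Sigma$ be a finite set of finite places containing those above $p$ and those where $U$ or $\rbar$ ramifies. The usual Chebotarev argument gives, for each $j\ge1$, a set $Q_j$ of a fixed size $t$ which kills the dual Selmer group. Its places have norm $1$ modulo $p^j$, and their Frobenius elements have distinct eigenvalues under $\rbar$. Lifts at these places are valued in a maximal torus.

By Proposition \ref{prop:galois}(1), a complex conjugation has fixed space of dimension $n^2$ on $\mathfrak g$. So the deformation ring with ramification in $\Sigma\cup Q_j$, framed at $\Sigma$, is generated over the local lifting rings at $\Sigma$ by $tn-[F:\Q]n^2$ elements.

The localized Hecke algebras are reduced and $\cO$-flat. By Carayol's lemma and self-duality, the representations $r_\pi$ glue to orthogonal representations over them. Proposition \ref{prop:galois}(2) identifies the action of the group $\Delta_{Q_j}$ of diamond operators with that of inertia at $Q_j$. Finite subgroups of $\mathbf G(F)$ have order prime to $p$, since $[F(\zeta_p):F]=p-1$ is large. Thus the modules of automorphic forms are projective over $\cO[\Delta_{Q_j}\times\Gamma]$.

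Patching their $\cO$-duals gives a finitely generated projective $S_\infty[\Gamma]$-module $M_\infty$. Here $S_\infty$ is a power series ring over $\cO$ in $tn+|\Sigma|\dim\mathfrak g$ variables. The quotient of $M_\infty$ by the augmentation ideal of $S_\infty$ is the dual of $\mathcal S(U,\cO)_\fm$. The action of $S_\infty$ factors through an action, commuting with $\Gamma$, of a power series ring in $tn-[F:\Q]n^2$ variables over the completed tensor product of the local lifting rings.

Away from $p$, the reduced flat lifting rings have relative dimension $\dim\mathfrak g$ \cite{BG}. By Noether normalization, $M_\infty$ is finite over $R^\square[[y_1,\dots,y_d]]$, where
\[
d=(|\Sigma|-[F:\Q])\dim\mathfrak g+tn-[F:\Q]n^2 .
\]

Put $M(V)=M_\infty\otimes_{\cO[\Gamma]}V$. This functor is exact. By Proposition \ref{prop:galois}(3), the action of $R^\square$ on $M(R(x)^\circ)$ factors through $R^x$ at each finite level, hence in the limit. This is the first axiom. Each $M(\sigma)$ is free over $S_\infty/\varpi$, which has dimension $\dim H+N+d$. This is the second axiom.

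Finally, by Nakayama's lemma, $M(\sigma)\ne0$ exactly when $\operatorname{Hom}_\Gamma(\sigma,\mathcal S(U,\F))_\fm\ne0$.
\end{proof}

\end{document}
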